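\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\bsq}{\rule{.8ex}{.9ex}}

\begin{document}
\begin{center}
{\Large\bf The Silhouette Construction for Ellipsoid Packings}

\vspace{1.5\baselineskip}
{\bf Summary}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

A construction is described that superimposes many lattice sphere packings, each stretched in its own way, with little interference between them. It yields packings of $\RR^n$ by congruent ellipsoids whose density exceeds the Minkowski bound $2^{-n}$ by more than any power of $n$, although the longest axis is only quasi-polynomially larger than the shortest. With more elongated ellipsoids the gain reaches $\exp(cn^{1/4})$.

\section{Introduction}

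Conway and Sloane \cite{CS96} found dense nonlattice packings by combining the section of a lattice by one subspace with its projection onto the complementary subspace. Behind such work lies the question of how much can be gained by giving up lattices. For spheres in high dimensions no gain is known. Minkowski's bound has been improved only by polynomial factors, and the best published bounds, $cn^2 2^{-n}$ \cite{Klartag} and $cn^2\log\log n\,2^{-n}$ \cite{AGZ,GGS}, come from lattices.

The same question can be asked for an ellipsoid. Its lattice packings have exactly the densities of lattice sphere packings, but a general packing may use rotated copies. Bezdek and Kuperberg \cite{BK} showed that this helps in three dimensions, by threading long ellipsoids through the channels of a sphere packing and then applying an affine map. Their work was continued in \cite{Sch,Donev}. The gains reported in these papers are modest constant factors.

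We will obtain a superpolynomial gain over Minkowski's bound while controlling the \emph{axis ratio}, the quotient of the longest axis by the shortest. For every $m\le n^{1/4}/70$ there is a periodic packing by congruent ellipsoids with
\[
\mbox{density}\ \ge\ 3^{m-2}\,2^{-n},\qquad \mbox{axis ratio}\ <\ (144m)^{18m}.
\]

This falls short of the problem for round spheres, whose bounds it does not improve. It is also purely asymptotic, and we do not claim that these densities are the best possible when the axis ratio is unrestricted.

Our terminology follows \cite{SPLAG}. In particular, norm means squared length and $\det$ is the Gram determinant. We write $B$ for the unit ball of $\RR^n$ and $\omega_n$ for its volume.

\section{The silhouette construction}

Nothing is gained by superimposing packings at random if each overlap is counted separately. Indeed, by the Brunn--Minkowski inequality, two ellipsoids of equal volume exclude each other from at least $2^n$ times that volume. So we arrange for many overlaps to coincide. An ellipsoid misses a whole row of others as soon as it misses their common silhouette. (The use of empty channels comes from \cite{BK}. For channels of higher dimension see \cite{HZZ}.)

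Write $\RR^n$ as an orthogonal sum of \emph{blocks}
\[
\RR^n=W_0\oplus W_1\oplus\cdots\oplus W_b,
\]
where $W_1,\ldots,W_b$ have dimension $r$ and $W_0$ has dimension $r_0\ge0$. Fix $j$ with $0<j<b$. A subspace $U$ is \emph{admissible} if it is the sum of $W_0$ and $j$ of the other blocks. It has dimension $k=r_0+jr$, and $V=U^\perp$ has dimension $l=n-k$. We denote orthogonal projection onto $V$ by $\pi_V$.

Let $\La$ be a lattice of minimal norm greater than $4$ that meets every block in a lattice of full rank. The unit balls centered on $\La$ form a packing of density $\delta=\omega_n/\sqrt{\det\La}$. As in \cite{CS96}, we consider the section $K=\La\cap U$ and the projection $N=\pi_V(\La)$, which satisfy $\det\La=\det K\cdot\det N$. The silhouette of the packing on $V$ has density at most
\begin{equation}\label{eq1}
\frac{\omega_l}{\sqrt{\det N}}\le\sigma\delta,
\qquad\mbox{where}\qquad
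\sigma:=\max_{U\ {\rm admissible}}\frac{\omega_l\sqrt{\det(\La\cap U)}}{\omega_n}.
\end{equation}

A \emph{word} is an element of $\{1,\ldots,q\}^b$. We say that $w$ \emph{beats} $u$ if $w_i>u_i$ for at least $b-j$ values of $i$. A set $S$ of $s$ words is a \emph{league} if its members are rearrangements of one another and, of any two of them, one beats the other.

Fix an integer $\lambda\ge2$. For $w\in S$, let $D_w$ be the linear map that multiplies $W_i$ by $\lambda^{w_i}$ for $i\ge1$, and $W_0$ by $\lambda$. The ellipsoids $E_w=D_wB$ are congruent, since they differ by permutations of the blocks. Their axis ratio is less than $\lambda^q$.

\begin{theorem}\label{th1}
Suppose that $\delta\le2^{-n}/20$ and
\begin{equation}\label{eq2}
s\left(1+\frac1\lambda\right)^{l}\sigma\le2^n .
\end{equation}
Then there is a periodic packing by translates of the ellipsoids $E_w$, $w\in S$, with density at least $s\,2^{-n}/9$.
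\end{theorem}

\noindent{\bf Proof.}
The lattice $P=\lambda^q\bigoplus_i(\La\cap W_i)$ is contained in every $D_w\La$. Since $2^n\delta\le1/20$, there is an integer $T$ for which $x:=2^nT\delta$ lies in $[1/5,1/4]$.

For each $w\in S$ choose $T$ points $t\in\RR^n/P$, all $sT$ choices being uniform and independent. For each choice, center a copy of $E_w$ at every point of $t+D_w\La$, and call the result a \emph{layer} of type $w$. Each layer is an affine image of the sphere packing $\La+B$, so it is a packing of density $\delta$.

Now discard every ellipsoid of type $u$ that meets either
\begin{itemize}
\item[(a)] another layer of type $u$, or
\item[(b)] a layer whose type beats $u$.
\end{itemize}
Since $S$ is a league, at least one member of each intersecting pair is discarded. The survivors therefore form a packing, and it is invariant under $P$.

Fix one layer, of type $u$, and consider its ellipsoid centered at $z$. Another layer of type $u$ meets this ellipsoid only if $z-t\in D_u(\La+2B)$, which has probability at most $2^n\delta$. So (a) has probability at most $x$.

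Next suppose that $w$ beats $u$. Choose an admissible $U$ such that $w_i>u_i$ for all the $b-j$ blocks making up $V$. A layer of type $w$ meets our ellipsoid only if
\[
D_w^{-1}(z-t)\in\La+B+D_w^{-1}D_uB .
\]
The map $D_w^{-1}D_u$ commutes with $\pi_V$, and on $V$ it shrinks all lengths by a factor of at least $\lambda$. Hence
\[
\pi_V\bigl(D_w^{-1}(z-t)\bigr)\in N+\left(1+\frac1\lambda\right)(B\cap V).
\]
The point $D_w^{-1}(z-t)$ is uniform modulo $\La$, so its projection is uniform modulo $N$. By (\ref{eq1}) this event has probability at most $(1+1/\lambda)^l\sigma\delta$. There are fewer than $sT$ such layers, so by (\ref{eq2}) the probability of (b) is also at most $x$.

The expected density of the survivors is thus at least
\[
sT\delta(1-2x)=s\,2^{-n}x(1-2x)\ge\tfrac{3}{25}\,s\,2^{-n}>\tfrac19\,s\,2^{-n},
\]
and some choice of layers does at least this well.~~~$\bsq$

\bigskip
In \S3 we find a lattice for which $\sigma$ is at most about $2^{k+n/2}$. At $k=n/2$ this is exactly the $2^n$ that appears in (\ref{eq2}). All of the gain will therefore come from taking $k$ slightly below $n/2$, that is, from a large league in which every contest is won by a clear majority of the blocks.

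\begin{theorem}\label{th2}
Let $m\ge1$ and $n\ge(70m)^4$ be integers. Then $\RR^n$ has a periodic packing by congruent ellipsoids of axis ratio less than $(144m)^{18m}$, with density at least $3^{m-2}\,2^{-n}$.
\end{theorem}

The proof is given at the end of \S3. The following cases are worth recording. In each of them $n$ is assumed to be sufficiently large.

\paragraph{Any fixed power.}
Given $a>0$, take $m=2+\lceil a\log_3n\rceil$. The density is at least $n^a2^{-n}$, and the axis ratio is $n^{O(\log\log n)}$, the implied constant depending on $a$.

\paragraph{Beyond all powers.}
Take $m=\lceil\log n\log\log n\rceil$. The density is at least $n^{\log\log n}\,2^{-n}$, and the axis ratio is $n^{O((\log\log n)^2)}$.

\paragraph{The largest gain.}
Take $m=\lfloor n^{1/4}/70\rfloor$. The density is at least
\[
3^{\,n^{1/4}/70-3}\;2^{-n},
\]
and the axis ratio is $\exp(O(n^{1/4}\log n))$.

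\paragraph{Comparison with lattices.}
Venkatesh conjectured that the greatest lattice packing density is at most $n^{O(1)}2^{-n}$ (see the discussion in \cite{Klartag}). If so, the packings in the last two cases are denser than every lattice packing of the same ellipsoid by more than any power of $n$.

\bigskip
We do not know whether ellipsoids of bounded axis ratio can exceed Minkowski's bound by a superpolynomial factor.

\section{The lattice and the league}

We first construct a lattice all of whose admissible sections are nearly as dense as Minkowski's bound allows us to expect. We use Siegel's mean value theorem \cite{Siegel}: if $r\ge2$ and $f\ge0$ is integrable on $\RR^r$, then the mean of $\sum_{0\ne v\in L}f(v)$ over lattices $L$ of covolume $c$ is $c^{-1}\int f$.

\begin{lemma}\label{le1}
Suppose that $r\ge2$, $r_0\le b$ and $k\le n/2$. Then there is a lattice $\La$ of minimal norm greater than $4$, meeting every block in a lattice of full rank, for which
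\[
\delta\le4^{-b}\,2^{-n},\qquad \sigma\le2^{\,k+n/2+2b+2}.
\]
\end{lemma}

\noindent{\bf Proof.}
Put $f(v)=e^{-k|v|^2/8}$ and $h=\sqrt{8\pi/k}$, so that $f$ has integral $h^r$ over each of $W_1,\ldots,W_b$. By Siegel's theorem, for each $i\ge1$ there is a lattice $M_i\subset W_i$ of covolume $h^r$ with
\[
\sum_{v\in M_i}f(v)\le2 .
\]
In $W_0$ take $M_0=h\ZZ^{r_0}$. For this lattice the sum is $\bigl(\sum_{t\in\ZZ}e^{-\pi t^2}\bigr)^{r_0}\le2^b$.

Let $M=M_0\oplus\cdots\oplus M_b$. Then $\sum_{v\in M}f(v)\le4^b$, so $M$ has at most $X:=4^be^{k/2}$ vectors of norm at most $4$. Choose a prime $p$ with $X<p\le2X$.

A nonzero $v\in M_i$ with $i\ge1$ satisfies $1+2f(v)\le2$, so its norm is at least $8\log2/k$. It follows that $M$ has minimal norm greater than $4/k$. Since $p^2>e^k>k$, no nonzero vector of norm at most $4$ lies in $pM$.

A random nonzero homomorphism $M\to\ZZ/p\ZZ$ therefore kills each such vector with probability less than $1/p$. As there are fewer than $p$ of them, some nonzero homomorphism kills none. Let $\La$ be its kernel. It has minimal norm greater than $4$, has index $p$ in $M$, and contains $pM$.

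Using $\omega_n\le(2\pi e/n)^{n/2}$ and writing $y=k/n$, we get
\[
\delta=\frac{\omega_n}{p\,h^n}\le4^{-b}\,2^{-n}\bigl(ye^{1-y}\bigr)^{n/2}\le4^{-b}\,2^{-n}.
\]

If $U$ is admissible, then $\La\cap U$ has index at most $p$ in $M\cap U$, which has covolume $h^k$. Hence
\begin{equation}\label{eq3}
\sqrt{\det(\La\cap U)}\le2\cdot4^b\left(\frac{8\pi e}{k}\right)^{k/2}.
\end{equation}
In Stirling's formula $\Gamma(t+1)=\sqrt{2\pi t}\,(t/e)^te^{\mu(t)}$ the function $\mu$ is decreasing, and so
\begin{equation}\label{eq4}
\frac{\omega_l}{\omega_n}\le\sqrt{\frac nl}\;(2\pi e)^{-k/2}\,\frac{n^{n/2}}{l^{l/2}} .
\end{equation}
Multiply (\ref{eq3}) by (\ref{eq4}), and use $n/l\le2$ and $n^n\le2^nk^kl^l$. This gives $\sigma\le2\sqrt2\cdot4^b\cdot2^k\cdot2^{n/2}$.~~~$\bsq$

\bigskip
Apart from the rearrangement condition, our leagues are sets of comparable tuples of the kind studied by Gowers and Long \cite{GL}. We need exponentially many words from a small alphabet, and can accept a small margin of victory. We base the construction on the familiar iterated cyclic tournament.

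We use Hoeffding's inequality \cite{Hoeffding}: the probability that the number of successes in $b$ independent trials falls at least $tb$ below its mean is at most $e^{-2t^2b}$, and likewise above.

\begin{lemma}\label{le2}
Let $m\ge1$, and put
\[
q=18m,\qquad b=72000\,m^3,\qquad \eta=\frac1{48m},\qquad j=\left(\frac12-\eta\right)b .
\]
Then there is a league of $3^m$ words.
\end{lemma}

\noindent{\bf Proof.}
Note that $j$ and $b/q$ are integers. The words will be indexed by the vectors $\alpha\in(\ZZ/3\ZZ)^m$. We fill the $b$ positions independently, each by the following experiment. Choose uniformly and independently an index $\nu\in\{1,\ldots,m\}$ and functions
\[
F:(\ZZ/3\ZZ)^{\nu-1}\to\ZZ/3\ZZ,\qquad G:(\ZZ/3\ZZ)^m\to\{1,\ldots,6m\}.
\]
Give $\alpha$ the letter
\[
6m\,\bigl[\alpha_\nu+F(\alpha_1,\ldots,\alpha_{\nu-1})\bigr]+G(\alpha),
\]
where $[\,\cdot\,]$ denotes the representative in $\{0,1,2\}$. For each $\alpha$ this letter is uniform on $\{1,\ldots,q\}$.

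Let $\alpha\ne\beta$ first differ in coordinate $\nu_0$, and name them so that $\beta_{\nu_0}=\alpha_{\nu_0}+1$. We compute the chance that $\beta$ receives a strictly greater letter than $\alpha$.
\begin{itemize}
\item If $\nu<\nu_0$, the two brackets agree and the values of $G$ are independent. The chance is $\frac12-\frac1{12m}$.
\item If $\nu=\nu_0$, the pair of brackets is equally likely to be $(0,1)$, $(1,2)$ or $(2,0)$. The chance is $\frac23$.
\item If $\nu>\nu_0$, the two letters are independent. The chance is $\frac12-\frac1{36m}$.
\end{itemize}
Altogether it is at least $\frac12+\frac1{6m}-\frac1{12m}=\frac12+4\eta$.

By Hoeffding's inequality with $t=2\eta$, the word of $\beta$ exceeds that of $\alpha$ in at least $(\frac12+2\eta)b$ positions, except with probability at most $e^{-250m}$. There are fewer than $9^m$ pairs to consider.

Similarly, fix $\alpha$ and a set $A$ of letters. Taking $t=\eta/2$, we see that the word of $\alpha$ uses letters from $A$ at most $|A|b/q+\eta b/2$ times, except with probability at most $e^{-15m}$. There are $3^m2^{18m}<e^{14m}$ choices of $\alpha$ and $A$.

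Since $9^me^{-250m}+e^{-m}<1$, there is an outcome with no exceptions of either kind. Fix one.

In each word, let $A$ be the set of letters that occur more than $b/q$ times. Their total excess is at most $\eta b/2$. So by changing at most $\eta b/2$ entries we can make every letter occur exactly $b/q$ times. The words are now rearrangements of one another. Any two of them have been altered in at most $\eta b$ positions altogether, so one still exceeds the other in at least $(\frac12+\eta)b=b-j$ positions. In particular they are distinct.~~~$\bsq$

\bigskip
\noindent{\bf Proof of Theorem \ref{th2}.}
Take $q$, $b$, $\eta$, $j$ and the league from Lemma~\ref{le2}, so that $s=3^m$, and put $\lambda=3/\eta=144m$. Write $n=br+r_0$ with $0\le r_0<b$.

The hypothesis $n\ge(70m)^4$ gives $r\ge2$ and $\eta n>500000\,m^3>b$. Hence
\[
k=r_0+jr\le\frac n2-\eta n+b\le\frac n2 .
\]
Lemma~\ref{le1} now supplies a lattice with $\delta\le2^{-n}/20$ and
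\[
\sigma\le2^{\,n-\eta n+3b+2}.
\]
Also $(1+1/\lambda)^l\le e^{\eta n/3}\le2^{\eta n/2}$. The left-hand side of (\ref{eq2}) is therefore at most
\[
2^n\cdot2^{\,2m+3b+2-\eta n/2}.
\]
The second exponent is negative, because $2m+3b+2\le216004\,m^3$ while $\eta n/2>250000\,m^3$.

So Theorem~\ref{th1} applies. It gives a periodic packing of density at least $3^m2^{-n}/9$, by congruent ellipsoids of axis ratio less than $\lambda^q=(144m)^{18m}$.~~~$\bsq$

\begin{thebibliography}{99}

\bibitem{AGZ}
E.~B. Abuya, N. Gargava and Y. Zhao, Stochastically evolving ellipsoids with symmetries, arXiv:2606.05105.

\bibitem{BK}
A. Bezdek and W. Kuperberg, Packing Euclidean space with congruent cylinders and with congruent ellipsoids, in \emph{Applied Geometry and Discrete Mathematics}, DIMACS Series 4, Amer. Math. Soc., 1991.

\bibitem{CS96}
J.~H. Conway and N.~J.~A. Sloane, The antipode construction for sphere packings, \emph{Invent. Math.} {\bf 123} (1996).

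\bibitem{SPLAG}
J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{Donev}
A. Donev, F.~H. Stillinger, P.~M. Chaikin and S. Torquato, Unusually dense crystal packings of ellipsoids, \emph{Phys. Rev. Lett.} {\bf 92} (2004), 255506.

\bibitem{GGS}
N. Gargava, M. Gr\"obner and M. Simkin, A cyclotomic gluing construction for lattice sphere packings, arXiv:2610.12619.

\bibitem{GL}
W.~T. Gowers and J. Long, The length of an $s$-increasing sequence of $r$-tuples, \emph{Combin. Probab. Comput.} {\bf 30} (2021).

\bibitem{HZZ}
M. Henk, G.~M. Ziegler and C. Zong, On free planes in lattice ball packings, \emph{Bull. London Math. Soc.} {\bf 34} (2002).

\bibitem{Hoeffding}
W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} {\bf 58} (1963), 13--30.

\bibitem{Klartag}
B. Klartag, Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid, \emph{Invent. Math.} (2026), arXiv:2504.05042.

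\bibitem{Sch}
A. Sch\"urmann, Dense ellipsoid packings, \emph{Discrete Math.} {\bf 247} (2002).

\bibitem{Siegel}
C.~L. Siegel, A mean value theorem in geometry of numbers, \emph{Ann. of Math.} {\bf 46} (1945), 340--347.

\end{thebibliography}
\end{document}
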